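\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}

\newcounter{paraga}[subsection]
\newcommand{\paraga}{\medskip\stepcounter{paraga}\noindent{\bf\arabic{paraga}.\ }}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\def\R{{\mathbb R}}\def\Z{{\mathbb Z}}\def\T{{\mathbb T}}\def\Q{{\mathbb Q}}
\def\eps{\varepsilon}\def\ka{\kappa}\def\la{\lambda}\def\om{\omega}
\def\th{\theta}\def\vt{\vartheta}\def\sig{\sigma}\def\Ga{\Gamma}\def\d{\partial}
\def\jW{{\mathscr W}}\def\jS{{\mathscr S}}\def\jZ{{\mathscr Z}}\def\jR{{\mathscr R}}
\def\jN{{\mathscr N}}\def\jY{{\mathscr Y}}\def\jB{{\mathscr B}}\def\jV{{\mathscr V}}
\def\jL{{\mathscr L}}\def\jJ{{\mathscr J}}\def\jF{{\mathscr F}}
\def\dist{{\rm dist}}\def\Id{{\rm Id}}
\def\norm#1{\Vert#1\Vert}

\begin{document}

\title{Arnold diffusion and equipartition at low energy\\
in generic Fermi--Pasta--Ulam--Tsingou chains}
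\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the existence of Arnold diffusion in the periodic Fermi--Pasta--Ulam--Tsingou
chain, with a fixed number of particles and at arbitrarily low energy.

More precisely, we consider the Hamiltonian
$$
H_W(q,p)=\sum_{j\in\Z/N\Z}\Big(\tfrac12p_j^2+W(q_{j+1}-q_j)\Big),
$$
where $N\geq7$ is prime. For $W$ in a residual set of $C^\infty$ potentials, and for any
finite list of distributions of the energy among the wave numbers, there are solutions of
arbitrarily small energy which come successively as close as one wishes to each of them.
In particular, some solutions carry almost all their energy from the lowest frequency to
equipartition, then to the highest frequency, and back. Only the function of one
variable $W$ is perturbed.
\end{abstract}

\section{The main results}

This paper deals with the exchange of energy between the normal modes of a ring of $N$
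identical particles joined by identical nonlinear springs.

\paraga Fermi, Pasta, Ulam and Tsingou \cite{FPU} expected a weak nonlinearity to spread
the energy of one mode over all the others, and their computations showed that it did not.
For fixed $N$ and small energy, KAM theory confirms this for most initial conditions: see
Rink \cite{R1,R2} and Henrici and Kappeler \cite{HK}. The invariant tori do not disconnect
the energy levels, however, and the question remains whether \emph{some} small solutions
transfer their energy. Kaloshin, Levi and Saprykina \cite{KLS} state it as an open problem.
So do Giuliani and Guardia \cite{GG}, who point out that no result on Arnold diffusion is
available for this model.

Both \cite{KLS} and \cite{GG} construct diffusion in lattices of pendulums, which are
\emph{a priori} unstable, with suitably chosen couplings. The low energy chain is
\emph{a priori} stable. The general theorems for such systems \cite{BKZ,KZ,CX,Ma,Gu}, and
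those on elliptic equilibria \cite{D,FPSS}, use perturbations which destroy the structure
of a chain. The formation of packets of modes \cite{BP,BCM} belongs to another regime, in
which $N$ grows as the energy decreases.

\paraga Let us fix the framework. We denote by $\jW$ the space of $W\in C^\infty(\R)$ with
$W(0)=W'(0)=0$ and $W''(0)=1$. With the topology of uniform convergence of each derivative
on compact sets, it is a Baire space. We set $r_j=q_{j+1}-q_j$ and restrict
$$
H_W=\sum_{j\in\Z/N\Z}\Big(\tfrac12p_j^2+W(r_j)\Big)
$$
to the invariant space $\sum q_j=\sum p_j=0$. Its quadratic part $H_2$ has action-angle
coordinates $(I_k,\vt_k)_{1\leq k\leq N-1}$, those of the travelling waves, in which
\begin{equation}\label{eq:modes}
H_2=\om\cdot I,\qquad
r_j=\sum_ka_k\cos\Big(\vt_k+\frac{2\pi jk}N\Big),
\end{equation}
where $\om_k=2\sin(\pi k/N)$ and $a_k=(2\om_kI_k/N)^{1/2}$. The \emph{spectrum} of a
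nonzero state is the vector ${\bf E}=(\om_kI_k/H_2)_k$. The modes $k$ and $N-k$ have the
same wavelength and the same frequency, and we set
$$
\jS=\Big\{e\in\R^{N-1}\ \Big|\ e_k\geq0,\quad \sum e_k=1,\quad e_k=e_{N-k}\Big\}.
$$
The vertices of this simplex correspond to the pure frequencies and its center to
equipartition.

Given $\delta>0$ and $e^1,\dots,e^{i_*}\in\jS$, a \emph{diffusion orbit} for these data is
a solution for which there are times $t_1<\dots<t_{i_*}$ with
$$
0<H_2<\delta\ \text{ on }[t_1,t_{i_*}],\qquad
|{\bf E}(t_i)-e^i|<\delta\quad(1\leq i\leq i_*).
$$

\paraga Our main result is the following.

\begin{thm}\label{thm:1}
Let $N\geq7$ be prime. There is a residual subset of $\jW$ such that, for each $W$ in this
subset, $H_W$ has a diffusion orbit for every $\delta>0$ and every finite sequence
in~$\jS$.
\end{thm}

For a fixed $W$, the Birkhoff normal form shows that such a transfer takes a time longer
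than any power of the inverse of the energy. Genericity cannot be dropped, as the harmonic
chain shows. By periodic extension, the theorem also gives diffusion in any ring whose
length has a prime factor $N\geq 7$, among the modes of spatial period $N$. We do not treat
chains with fixed ends, or a prescribed potential such as the quartic polynomial of
\cite{FPU}. We obtain a sequence of energies tending to zero, not all small energies.

\paraga Theorem~\ref{thm:1} follows from a perturbative statement, which occupies most of
the paper.

\begin{thm}\label{thm:2}
Let $N\geq7$ be prime. Fix $W\in\jW$, $\delta>0$ and a finite sequence in $\jS$. For every
integer $\ka$ and every $\alpha>0$, there is $\widetilde W\in\jW$ with
$\norm{\widetilde W-W}_{C^\ka(\R)}<\alpha$ such that $H_{\widetilde W}$ has a diffusion
orbit for these data.
\end{thm}

\paraga Here is the method. We work at an amplitude $\eps$, where the perturbations allowed
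are much larger than the remainder of a normal form of high order, as in \cite{D}. The
equality $\om_k=\om_{N-k}$ provides slow angles. Adding two monomials to $W$ creates, in
these angles, a periodic orbit with a transverse homoclinic orbit, above each point of a
path of spectra.

We then want to modify the transition along the homoclinic orbit without modifying the
dynamics near the periodic one. This principle goes back to Arnold's example \cite{A}.
Marco \cite[Section 3]{Ma} implements it with Hamiltonians supported in a flow box, and the
resulting polysystems are studied in \cite{Mo,GT}. A function of a single elongation cannot
be supported in a flow box, and we replace this by the following observation. On a torus
$I={\rm const}$, the elongation $r_0$ has a unique maximum $\sum a_k$, reached when all the
waves are in phase. We arrange that the homoclinic orbit passes through this configuration
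and that the periodic orbit does not. We then add to $W$ a rapidly oscillating term whose
amplitude increases very steeply with $r$. At every point of the path, this term has some
size $\mu$ on the homoclinic orbit and size about $\mu^{10}$ on the periodic orbit. Each
homoclinic excursion now produces a jump of the actions, which we select by choosing the
number of turns made before it.

\paraga Section~\ref{sec:setting} contains the normal form and the homoclinic orbit. In
Section~\ref{sec:pert} we define $\widetilde W$ and compute the jumps. In
Section~\ref{sec:proofs} we chain the jumps and prove the two theorems. Three classical
tools are stated in Appendix~\ref{app}.

\section{The setting}\label{sec:setting}

From now on the data of Theorem~\ref{thm:2} are fixed. We may assume that $\ka$ is even and
$\ka\geq6$. We set $N_0=(N-1)/2\geq3$.

\subsection{Resonances}

\paraga A \emph{harmonic} is a vector $m\in\Z^{N-1}$, with norm $\norm m=\sum|m_k|$. A
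homogeneous polynomial of degree $D$ in $(q,p)$ contains only exponentials
$e^{im\cdot\vt}$ with $\norm m\leq D$ and $\norm m\equiv D$ mod $2$. The cyclic shift of the
particles acts by $\vt_k\mapsto\vt_k+2\pi k/N$. An invariant function therefore contains
only harmonics with $\sum km_k\equiv0$ mod $N$. All our changes of variables will commute
with this shift.

For $1\leq k\leq N_0$, let $f_k$ be the vector with entry $1$ at $k$, entry $-1$ at $N-k$,
and zeros elsewhere. Let $\jZ\subset\om^\perp$ be the real span of the $f_k$. The numbers
$\om_1,\dots,\om_{N_0}$ are, in some order, the numbers $2\sin(2\pi j/N)$,
$1\leq j\leq N_0$. They are independent over $\Q$, because the nontrivial $N$-th roots of
unity are. Hence the invariant harmonics with $\om\cdot m=0$ form the lattice
$$
\jR=\Big\{\sum c_kf_k\ \Big|\ c_k\in\Z,\quad\sum kc_k\equiv0\ {\rm mod}\ N\Big\}.
$$
Its nonzero elements have even norm, at least $6$.

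\paraga It follows that the Birkhoff normal form of order four is $\om\cdot I+Q(I)$, with
$Q$ a quadratic form (see \cite{R1,HK}). It is the sum of a term which depends only on
$W'''(0)$ and of the average of the quartic part, which by (\ref{eq:modes}) is
\begin{equation}\label{eq:Q}
\frac{W''''(0)}{16N}\Big(2(\om\cdot I)^2-\sum\om_k^2I_k^2\Big).
\end{equation}
Time reversal exchanges $I_k$ and $I_{N-k}$ for all $k$, and preserves $Q$. So $\jZ$ is
orthogonal, for the Hessian $Q''$, to the vectors which satisfy $I_k=I_{N-k}$.

\paraga Choose integers $L'>L\geq2\ka$ with $L+2\equiv2L'+3\equiv0$ mod $N$, and set
$$
m^1=Lf_1+f_2,\qquad m^2=L'f_2+f_3,\qquad D_i=\norm{m^i}.
$$
Then $\jR_0=\Z m^1+\Z m^2$ is contained in $\jR$, and $3\ka<D_1<D_2$. Moreover
$$
\norm{c_1m^1+c_2m^2}\geq2(L-1)|c_1|+D_2|c_2|.
$$
So the shortest nonzero elements of $\jR_0$ are $\pm m^1$, and the only elements of norm at
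most $D_2$ which are not multiples of $m^1$ are $\pm m^2$.

Let $A$ be the matrix $(Q''(m^i,m^j))$. We can assume that
\begin{equation}\label{eq:nondeg}
Q''\text{ is nondegenerate on }\om^\perp\text{ and on }\jZ,\qquad
A_{11}A_{12}\det A\neq0.
\end{equation}
Indeed, each condition is the nonvanishing of a polynomial in $W''''(0)$. By (\ref{eq:Q})
its leading coefficient is nonzero, since $\sum\om_k^2I_k^2$ is definite and
$\sum\om_k^2m^1_km^2_k\neq0$. It suffices to add to $W$ a small multiple of $r^4$, cut off
away from $0$.

\paraga Choose a smooth path $e(\sig)$, $\sig\in[0,1]$, in the relative interior of $\jS$,
which passes in the right order through distinct points $\delta/4$-close to the $e^i$. Set
$$
I(\sig)=\big(e_k(\sig)/\om_k\big)_k+I^*,\qquad I^*\in\jZ.
$$
Then $\om\cdot I(\sig)=1$, and the numbers $f_k\cdot\nabla Q(I(\sig))=Q''(f_k,I^*)$ do not
depend on $\sig$. By (\ref{eq:nondeg}) we can choose $I^*$ so that they are a small nonzero
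multiple of $(1,-L,LL',\Omega_4,\dots,\Omega_{N_0})$, where
$1,\Omega_4,\dots,\Omega_{N_0}$ are independent over $\Q$. We take the multiple so small
that the $I_k(\sig)$ are positive and the spectrum of $I(\sig)$ is $\delta/4$-close to
$e(\sig)$. For $m\in\jR$ and every $\sig$ we then have
\begin{equation}\label{eq:res}
m\cdot\nabla Q(I(\sig))=0\iff m\in\jR_0.
\end{equation}

\subsection{The normal form}

Complete $m^1,m^2$ to a basis of $\Z^{N-1}$ with vectors ${\bf b}^1,\dots,{\bf b}^d$, where
$d=N-3$. This is possible because $f_1,m^1,m^2$ generate the same lattice as $f_1,f_2,f_3$.
We get symplectic coordinates $(y,\th,z,\xi)$, with $\xi=(\psi,\chi)$, by
$$
I=\sum y_i{\bf b}^i+z_1m^1+z_2m^2,\quad
\th_i={\bf b}^i\cdot\vt,\quad\psi=m^1\cdot\vt,\quad\chi=m^2\cdot\vt.
$$
We write $\om\cdot I=\bar\om\cdot y$, and $y(\sig)$ for the $y$-component of $I(\sig)$. The
shift fixes $\xi$ and translates $\th$ by an element $\th^\sharp\in\T^d$ of order $N$. With
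$\varsigma=-{\rm sign}\,A_{11}$, set
$$
H^\flat_\eps=\eps^{-2}H_W(\eps q,\eps p)
+\varsigma\eps^\ka\sum_jr_j^{D_1}+\eps^{\ka+1}\sum_jr_j^{D_2}.
$$
This is a smooth family, equal to $\om\cdot I$ at $\eps=0$.

\begin{lemma}\label{lem:nf}
Let $K>\ka+2$. For $I$ in a neighborhood of the path, independent of $\eps$, there is a
smooth family of symplectic maps $\Psi_\eps=\Id+O(\eps)$, commuting with the shift, such
that $H^\flat_\eps\circ\Psi_\eps=\jN+O(\eps^K)$ with all derivatives. Here $\jN$ does not
depend on $\th$, is smooth in $\eps$, and
$$
\jN=Z_\eps(I)+\varsigma\eps^\ka V_1(I)\cos\psi
+\eps^{\ka+1}\big(V_2(I)\cos\chi+V_0(I,\psi)\big)+O(\eps^{\ka+2}),
$$
with $Z_\eps=\om\cdot I+\eps^2Q+O(\eps^4)$ and $V_1,V_2>0$. The terms displayed do not
depend on $K$.
\end{lemma}

\begin{proof}
The Taylor coefficients of $H^\flat_\eps$ in $\eps$ are polynomials in $(q,p)$. We first
remove, order by order, the harmonics with $\om\cdot m\neq0$. The terms of odd degree
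disappear, so the result is $\om\cdot I+\eps^2Q+O(\eps^4)$. We then remove the harmonics of
$\jR\setminus\jR_0$. At order $\eps^j$ this is done by the flow of $\eps^{j-2}\Xi$, where
$\Xi$ solves a homological equation for $Q$. Only finitely many harmonics occur, so by
(\ref{eq:res}) the divisors do not vanish near the path. The functions $\Xi$ commute with
$\om\cdot I$. We let $\jN$ be the resulting Taylor polynomial of degree $K-1$.

Consider first the terms which come from $W$ alone. They have even order $j$. After the
first step their harmonics have norm at most $j+2$, hence at most $3(j-2)$ if $j\geq4$. The
latter bound survives the second step, since a bracket adds the weights $j-2$ and at most
adds the norms. As $D_1>3\ka$, up to order $\ka+1$ only the harmonic $0$ remains.

Consider now the two added sums. In the first step, the interaction of
$\eps^\ka\sum r_j^{D_1}$ with the cubic terms has order $\ka+1$, but it has odd degree and
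is removed. All other interactions, in either step, have order at least $\ka+2$. So the
added sums contribute at orders $\ka$ and $\ka+1$ only through their harmonics in $\jR_0$.
These were listed above. Finally, the coefficient of $e^{\pm im^i\cdot\vt}$ in
$\sum r_j^{D_i}$ is $ND_i!\prod_k(a_k/2)^{|m^i_k|}/|m^i_k|!$, which is positive.
\end{proof}

Since $\det A\neq0$, the function $Z_\eps(y,\cdot)$ has a critical point
$z^\eps(y)=z^0(y)+O(\eps^2)$, where $z^0$ is linear. By (\ref{eq:res}), the path lies in the
graph of $z^0$. The critical value is
$$
h(y)=\bar\om\cdot y+\eps^2\bar Q(y)+O(\eps^4).
$$
The form $\bar Q$ is nondegenerate on $\bar\om^\perp$. Indeed, it represents $Q$ on the
$Q''$-orthogonal of $\R m^1+\R m^2$ in $\om^\perp$, and (\ref{eq:nondeg}) applies.

Set $z=z^\eps(y)+\eps^{\ka/2-1}P$ and $\la=\eps^{\ka/2+1}$. As $\ka/2-1\geq2$, we get
$\jN=h(y)+\eps^\ka G$, where
\begin{equation}\label{eq:G}
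G=\tfrac12AP\cdot P+\varsigma V_1(y)\cos\psi
+\eps\big(V_2(y)\cos\chi+V_0(y,\psi)\big)+O(\eps^2)
\end{equation}
is smooth in $\eps$, and the $V_i$ are evaluated at $z^0(y)$. In the slow time
$\tau=\la t$, the equations of $\jN$ read
\begin{equation}\label{eq:slow}
y'=0,\qquad\xi'=\d_PG,\qquad P'=-\d_\xi G,\qquad
\th'=\la^{-1}\nabla h(y)+B_0,
\end{equation}
where $B_0$ is a smooth function of $(y,P,\xi,\eps)$.

\subsection{The homoclinic orbit and the return map}

\paraga We first study the system $G$, with $y$ as a parameter.

\begin{lemma}\label{lem:hom}
There is a smooth function $g_0(y)$ near the path such that, for $g$ near $g_0(y)$ and
small $\eps\geq0$, the level $\{G=g\}$ has a return map $f$ to the section $\{\chi=\pi\}$,
written in the coordinates $w=(\psi,P_1)$, with the following properties.
\begin{enumerate}
\item $f$ has a hyperbolic fixed point $o$. At $\eps=0$ its trajectory lies in
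$\{\psi=\pi\}$, and its period has nonzero derivative with respect to $g$.
\item $f$ has a homoclinic orbit $w_i=f^i(w_0)$. At $\eps=0$ its trajectory meets
$\{\xi=(0,0)\}$ exactly once, between $w_0$ and $w_1$.
\item The separation of the invariant curves of $o$ is $\eps$ times a smooth function which
has a simple zero at the homoclinic point.
\end{enumerate}
All these objects are smooth in $(y,g,\eps)$, up to $\eps=0$.
\end{lemma}

\begin{proof}
Set $\Lambda=(|A_{11}|V_1)^{1/2}$ and $c_*=A_{12}/A_{11}\neq0$. At $\eps=0$,
$$
\psi''=-\Lambda^2\sin\psi,\qquad\chi'=c_*\psi'+\nu,
$$
where $\nu=P_2\det A/A_{11}$ is constant. Moreover $G=G_p+A_{11}\nu^2/(2\det A)$, where
$$
G_p=\frac{(A_{11}P_1+A_{12}P_2)^2}{2A_{11}}+\varsigma V_1\cos\psi.
$$
For $\nu>0$ the saddle $\psi=\pi$ gives a hyperbolic periodic orbit of period $2\pi/\nu$.
It has the homoclinic trajectories
$$
\psi=\psi_0(\Lambda\tau),\qquad\chi=\chi_0+c_*\psi+\nu\tau,\qquad
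\text{where }\psi_0(x)=2\arctan\sinh x.
$$
Along them $\chi'>0$ if $\nu>2|c_*|\Lambda$, so that $f$ is then defined near the
separatrix. For $\eps>0$,
$$
G_p'=\eps\psi'\big(c_*V_2\sin\chi-\d_\psi V_0\big)+O(\eps^2).
$$
The term in $V_0$ integrates to zero. As $\psi_0$ is odd, the Melnikov function is
$$
c_*V_2\,\mathcal I(\nu/\Lambda)\sin\chi_0,\qquad
\mathcal I(\nu_0)=\int_\R\psi_0'(x)\,e^{i(c_*\psi_0(x)+\nu_0x)}\,dx\in\R.
$$
The function $\mathcal I$ is the Fourier transform of a nonzero, exponentially decreasing
function. So it is analytic and not identically zero. Fix $\nu_0>2|c_*|$ with
$\mathcal I(\nu_0)\neq0$, and let $g_0(y)$ be the energy of the periodic orbit with
$\nu=\nu_0\Lambda(y)$. The simple zero $\chi_0=0$ gives the homoclinic orbit
(Appendix~\ref{app}, \S1).
\end{proof}

Choose coordinates $(u,s)$ centered at $o$, smooth in the parameters, in which the local
unstable and stable curves are $\{s=0\}$ and $\{u=0\}$. Fix a small box
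$\jB=\{|u|,|s|\leq u_0\}$, on which $Df$ is close to a diagonal hyperbolic matrix. Fix
$\ell$ such that $w_{-\ell}$ and $w_\ell$ lie on these two axes, in the interior of $\jB$.
Fix small neighborhoods $\jV_i$ of the $w_i$, $|i|\leq\ell$. We choose them so that the
trajectories issued from $\jB$, or from $\jV_i$ with $i\neq0$, avoid a fixed neighborhood of
$\xi=(0,0)$ until their next return. These choices depend only on the limit $\eps=0$, and
not on $K$.

\paraga We now restrict to the level $\{\jN=1\}$, where $g=g(y)=\eps^{-\ka}(1-h(y))$. Moving
$y(\sig)$ in the direction of $\bar\om$, we get a curve $y_\eps(\sig)=y(\sig)+O(\eps^2)$, of
bounded length, on which $g=g_0$. Let $\jY$ be its $\eps^{\ka+1}$-neighborhood. There
$g=g_0+O(\eps)$. By (\ref{eq:slow}), the return map of $\jN$ is
\begin{equation}\label{eq:Phi0}
\Phi_0(y,\th,w)=\big(y,\ \th+\Theta(y,w),\ f_y(w)\big),\qquad
\Theta=\la^{-1}T\,\nabla h+B.
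\end{equation}
The return time $T$ and the vector $B$ are smooth functions of $(y,g,w,\eps)$, evaluated at
$g=g(y)$. We set $\rho(y)=\Theta(y,o)\in\R^d$.

\begin{lemma}\label{lem:twist}
For small $\eps$, $\norm{D\rho(y)^{-1}}\leq1$ on $\jY$.
\end{lemma}

\begin{proof}
Suppose that $|D\rho\,x|\leq1$ for a unit vector $x$, and set
$\dot g=-\eps^{-\ka}\nabla h\cdot x$. Since $\la\leq\eps^4$, and with $T$ evaluated at $o$,
$$
Th''x+(\d_yT\cdot x+\dot g\,\d_gT)\nabla h+\la(\d_yB\,x+\dot g\,\d_gB)=O(\eps^4).
$$
As $\d_gT\neq0$ and $\nabla h=\bar\om+O(\eps^2)$, this forces $\dot g=O(1)$. Hence
$\bar\om\cdot x=O(\eps^2)$. The same equation then shows that $\bar Q''x$ is
$O(\eps^2)$-close to the line $\R\bar\om$. For small $\eps$ this contradicts the
nondegeneracy of $\bar Q$ on $\bar\om^\perp$.
\end{proof}

\section{Perturbation of the homoclinic transition}\label{sec:pert}

\subsection{The new potential}

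\paraga Let $v(y)=\sum a_k$, evaluated at $z=z^0(y)$. Let $v_-$ and $v_+$ be its minimum and
maximum on the path. For $y\in\jY$ and bounded $P$,
\begin{equation}\label{eq:top}
|r_j\circ\Psi_\eps|\leq v(y)+O(\eps).
\end{equation}
By (\ref{eq:modes}), $r_0$ reaches the value $\sum a_k$ only at $\vt=0$, where it has a
nondegenerate maximum. The maxima of the other $r_j$ are the translates of this point by the
shift, and all of them lie in $\{\xi=(0,0)\}$.

Let $(P(\tau),\xi(\tau))$ be the trajectory from $w_0$ to $w_1$, and set
$$
R(\th,\tau)=r_0\circ\Psi_\eps\big(y,\th,P(\tau),\xi(\tau)\big).
$$
This function is smooth in $(y,g,\eps)$. At $\eps=0$, since $\chi'>0$, it has a unique
maximum, which is nondegenerate and equal to $v(y)$. We can therefore fix a smooth cutoff
$\zeta(\th,\tau)$ and a number $\Delta\in\,]0,v_-/4[$, independent of $K$, such that for
small $\eps$:
\begin{itemize}
\item[(a)] on the support of $\zeta$, the function $R$ has a single critical point, a
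nondegenerate maximum with value $v(y)+O(\eps)$, and $\zeta=1$ near it;
\item[(b)] $R\leq v(y)-\Delta$ where $\zeta\neq1$;
\item[(c)] $r_j\circ\Psi_\eps\leq v(y)-\Delta$ for all $j$, near the trajectories issued
from $\jB$ or from $\jV_i$, $i\neq0$, until their next return.
\end{itemize}

\paraga Set $r_*=v_++2$. Take $\zeta_0\in C_c^\infty(\R)$ equal to $1$ on $[-r_*,r_*]$, and
$\zeta_1\in C_c^\infty(]0,r_*[)$ equal to $1$ on $[v_-/2,v_++1]$. Given $\gamma_0>0$ and a
negative power $M$ of $\eps$, define
$$
\gamma(r)=\gamma_0\,10^{(r_*-r)/\Delta},\qquad
S(r)=\zeta_1(r)\,\eps^{\gamma(r)}\cos(Mr),
$$
\begin{equation}\label{eq:Wtilde}
\widetilde W(\eps r)=W(\eps r)+\eps^2\Big(\zeta_0(r)
\big(\varsigma\eps^\ka r^{D_1}+\eps^{\ka+1}r^{D_2}\big)+S(r)\Big).
\end{equation}
Then $\widetilde W\in\jW$. In the region (\ref{eq:top}), the rescaled Hamiltonian
$\eps^{-2}H_{\widetilde W}(\eps q,\eps p)$ equals $H^\flat_\eps+\sum_jS(r_j)$. We set
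$$
\mu=\mu(y)=\eps^{\gamma(v(y))}\leq\eps^{\gamma_0},
$$
and we take $K\geq10\gamma(v_-/2)$, so that $\eps^K\leq\mu^{10}$. When $y$ moves by
$O(\eps)$, $\mu$ changes by a factor which tends to $1$. We ignore such changes.

\paraga {\bf Order of the choices.} The exponent of $M$ is fixed in Lemma~\ref{lem:span}.
A few other powers of $\eps$ are fixed afterwards, then $\gamma_0$ and $K$, and finally
$\eps$. The letter $C$ denotes positive exponents which may depend on the powers already
fixed, \emph{but never on $\gamma_0$ or $K$}. Multiplicative constants and powers of
$|\log\eps|$ may depend on $\gamma_0$ and $K$, and are absorbed in $\eps^{-C}$. Since
$\gamma_0$ is chosen after all the $C$'s, we may use $\mu\leq\eps^C$ for each of them. For
instance, the derivatives of $\Phi_0$ of any fixed order are $O(\eps^{-C})$, and
\begin{equation}\label{eq:small}
\norm{\widetilde W-W}_{C^\ka}
=O\big(\eps^2+\eps^{\gamma_0-2\ka}M^\ka\big)=O(\eps^2).
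\end{equation}

\subsection{The Melnikov potential}

\paraga Let $\Phi$ be the return map to $\{\chi=\pi\}$ of the rescaled Hamiltonian composed
with $\Psi_\eps$, on its level $1$, in the coordinates $(y,\th,w)$. Define
$$
\jL(y,\th)=\int\sum_jS(r_j\circ\Psi_\eps)\,dt,
$$
where the integral is taken along the trajectory of $\jN$ from $(y,\th,w_0)$ to its first
return. We write $\nabla\jL$ for the gradient in $\th$.

\begin{lemma}\label{lem:return}
For $y\in\jY$, the derivatives of $\jL$ of order at most $2$ are $O(\eps^{-C}\mu)$.
Moreover:
\begin{enumerate}
\item for $w\in\jB$, or $w\in\jV_i$ with $i\neq0$, $\Phi$ is $\mu^9$-close to $\Phi_0$ in
the $C^1$ norm;
\item for $w\in\jV_0$, $\Phi$ is $\eps^{-C}\mu$-close to $\Phi_0$ in the $C^1$ norm, and its
$y$-component is
$$
y-\nabla\jL(y,\th)+O\big(\eps^{-C}\mu\,(\mu+|w-w_0|)\big).
$$
\end{enumerate}
\end{lemma}

\begin{proof}
The Hamiltonian is $\jN+\jF$, with $\jF=\sum S(r_j\circ\Psi_\eps)+O(\eps^K)$. The function
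$\gamma$ is decreasing and $\gamma(v-\Delta)=10\gamma(v)$. So the $C^3$ norm of $\jF$ is
$O(\eps^{-C}\mu)$ by (\ref{eq:top}), and is $O(\eps^{-C}\mu^{10})$ in the region (c).

Solve the energy equation for $P_2$ and take $\chi$ as the time. For $\jN$ we get a
triangular system: $y$ is constant, the equation for $w$ involves only $(y,w)$, and $\th$
appears in no right-hand side. The derivatives of the $w$-equation with respect to $w$ are
bounded, and all other derivatives are $O(\eps^{-C})$. So its Lipschitz constant is bounded
in the norm
\begin{equation}\label{eq:norm}
\eps^{-c}|\delta y|+\eps^c|\delta\th|+|\delta w|,
\end{equation}
for a large exponent $c$. The term $\jF$ changes the vector field by at most
$\eps^{-C}\norm\jF_{C^2}$ in the $C^1$ norm. Gronwall's lemma, applied to the system and to
its variational equation over a time $2\pi$, gives the $C^1$ bounds. The last formula
follows by integrating $\dot y=-\d_\th\jF$ and replacing the trajectory by the one which
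defines $\jL$.
\end{proof}

\paraga The next lemma says that the jumps point in all directions.

\begin{lemma}\label{lem:span}
One can choose $M=\eps^{-C}$ so that, for every $y\in\jY$ and every unit vector
$x\in\R^d$,
$$
\max_\th\ x\cdot\nabla\jL(y,\th)\geq\eps^C\mu.
$$
\end{lemma}

\begin{proof}
The function $x\cdot\nabla\jL$ has zero mean. It is thus enough to find a uniformly bounded
function $\varphi$ on $\T^d$ such that, with $\varphi_x=x\cdot\nabla\varphi$,
$$
\Big|\int\jL\,\varphi_x\,d\th\Big|\geq\eps^C\mu.
$$
We take $\varphi$ invariant under the translation by $\th^\sharp$. Let $\beta(\tau)$ be the
increment of $\th$ along the trajectory. The $N$ terms of $\jL$ give the same contribution,
so by (b)
$$
\int\jL\,\varphi_x\,d\th=\frac N\la\,{\rm Re}\iint e^{iMR}\,{\sf a}\,d\th\,d\tau
+O(\eps^{-C}\mu^{10}),
$$
where ${\sf a}=\zeta\,\eps^{\gamma(R)}\varphi_x(\th-\beta(\tau))$. If $\varphi$ is bounded
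in $C^{d+7}$, then $\norm{\sf a}_{C^{d+6}}\leq\eps^{-C_0}\mu$, where $C_0$ does not depend
on $M$. We set $M=\eps^{-C_0-1}$.

Let $(\th_*,\tau_*)$ be the critical point in (a). Set
$$
\Sigma=-R''(\th_*,\tau_*)>0,\qquad\th_0=\th_*-\beta(\tau_*),\qquad
\varpi=MR(\th_*,\tau_*)-\frac{\pi(d+1)}4.
$$
At this point $\eps^{\gamma(R)}=(1+o(1))\mu$. Since the translation by $\th^\sharp$ acts
freely, we can prescribe $\varphi_x$ near $\th_0$. We apply the stationary phase formula
(Appendix~\ref{app}, \S2), in two cases.

\vskip1mm$\bullet$ If $|\cos\varpi|\geq1/2$, take $\varphi_x=1$ near $\th_0$. Up to a factor
of the order of $M^{-(d+1)/2}$, the real part of the double integral is
$(1+o(1))\mu\cos\varpi+O(\eps\mu)$.

\vskip1mm$\bullet$ Otherwise $|\sin\varpi|\geq1/2$. Take $\varphi_x=|\th-\th_0|^2$ near
$\th_0$. Then ${\sf a}$ vanishes to second order at the critical point. Its Hessian there is
nonnegative, with $\th$-block $(2+o(1))\mu\,\Id$. So ${\rm tr}(\Sigma^{-1}{\sf a}'')$ is at
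least a positive constant times $\mu$. Up to the same factor as before, the real part is
$$
M^{-1}\Big(\tfrac12\sin\varpi\ {\rm tr}(\Sigma^{-1}{\sf a}'')+O(\eps\mu)\Big).
$$
In both cases we get the required bound.
\end{proof}

\subsection{Unstable arcs and their jumps}

\paraga Fix $c>\ka+2$ in (\ref{eq:norm}) so large that, in this norm,
\begin{equation}\label{eq:block}
D\Phi={\rm diag}(\Id,\Id,Df_y)+O(\eps^3),
\end{equation}
and that $f_y$ and the coordinates $(u,s)$ vary by $O(\eps^3)$ in $C^1$ when $y$ varies by
$O(\eps^c)$. An \emph{unstable arc} is a $C^1$ graph $u\mapsto(y,\th,s)$ over $[-u_0,u_0]$,
with $|s|\leq u_0$ and slope at most $1$ in the norm (\ref{eq:norm}). It is \emph{thin} if
$y$ varies by at most $\mu^6$ on it. We then write $y(\Ga)$ for any value of $y$ on the arc
$\Ga$. In this subsection $y(\Ga)$ is $\frac34\eps^{\ka+1}$-close to the curve $y_\eps$, so
that all the points considered lie over $\jY$.

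Set $n_1=\lceil1/\eps\rceil$. We denote by $\varkappa<1$ a contraction rate, independent of
$\eps$, for the hyperbolic estimates in $\jB$. Note that $\varkappa^{n_1}$ is smaller than
any power of $\eps$, hence than any power of $\mu$.

\begin{lemma}\label{lem:arcs}
Let $\Ga$ be a thin unstable arc and $3n_1\leq n\leq\mu^{-3}$. Then
$\Phi^{n+2\ell+n_1}(\Ga)$ contains a thin unstable arc $\Ga_n$ with the following property.
If $(y^i,\th^i,w^i)$ is the orbit from $\Ga$ to a point of $\Ga_n$, then $w^i\in\jB$ for
$i\leq n$ and for $i\geq n+2\ell$, and $w^{n+\ell+i}\in\jV_i$ for $|i|\leq\ell$.
\end{lemma}

\begin{proof}
By (\ref{eq:block}), the part over $\jB$ of the image of an unstable arc is an unstable arc,
and $\Phi^{-1}$ contracts its $u$-coordinate by the factor $\varkappa$. After $n\geq n_1$
such steps, $|s|$ and the slope are $O(\eps^3)$. During these steps $y$ moves by at most
$n\mu^9\leq\mu^6$.

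Apply $\Phi^{2\ell}$ to a short piece of this arc, of fixed length, near $w_{-\ell}$. Its
image is $O(\eps^3)$-close in $C^1$ to a piece of the unstable curve of $f_y$ through
$w_\ell$, with $(y,\th)$ constant. By Lemma~\ref{lem:hom}(3), it contains a graph over
$|u|\leq\eps^2$ with slope $O(1/\eps)$.

Iterate this graph, keeping at each step only the part where $|u|\leq\eps^2$. The map $f_y$
preserves the axes. So in this strip, the derivatives of the new $u$ with respect to
$(y,\th,s)$ are $O(\eps^2)$. Thus the image still covers $|u|\leq\eps^2$, the coordinate $u$
is expanded, and the slope decreases by a definite factor as long as it exceeds $1$. After
$O(|\log\eps|)$ steps the slope is at most $1$. We then keep the whole part over $\jB$, and
$O(|\log\eps|)$ further steps give an unstable arc. This defines $\Ga_n$.

At time $n+2\ell$ the preimage of $\Ga_n$ has diameter $O(\eps^{-C}\varkappa^{n_1})$, and
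afterwards $y$ moves by at most $n_1\mu^9$. So $\Ga_n$ is thin.
\end{proof}

\paraga Let $\eta$ be a positive power of $\eps$, to be fixed in Section~\ref{sec:proofs}.
We say that $y$ is \emph{safe} when
$$
\dist(m\cdot\rho(y),2\pi\Z)\geq\mu^2\qquad\text{for all }m\in\Z^d,\ 0<|m|\leq\eta^{-2}.
$$

\begin{lemma}\label{lem:jump}
Let $\Ga$ be a thin unstable arc such that $y=y(\Ga)$ is safe. For any $\bar\th\in\T^d$
there is $n$ such that
$$
y(\Ga_n)=y-\nabla\jL(y,\bar\th)+O(\eps^{-C}\mu\eta),
$$
where $C$ does not depend on $\eta$. Along the orbits from $\Ga$ to $\Ga_n$, the variable
$y$ moves by $O(\eps^{-C}\mu)$.
\end{lemma}

\begin{proof}
Take an orbit as in Lemma~\ref{lem:arcs}. By Lemma~\ref{lem:return}, $|y^i-y|\leq\mu^5$ for
$i\leq n+\ell$, and $y^i-y=O(\eps^{-C}\mu)$ afterwards. So $(w^i)$ is a pseudo-orbit of the
single map $f_y$. Its errors are $O(\eps^{-C}\mu^5)$ up to time $n+\ell$, and
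$O(\eps^{-C}\mu)$ afterwards. Hyperbolicity in $\jB$ gives
$$
|s^i|\leq u_0\varkappa^i+O(\eps^{-C}\mu^5),\qquad
|u^i|\leq u_0\varkappa^{n-i}+O(\eps^{-C}\mu^5)\qquad(i\leq n),
$$
and also $u^{n+2\ell}=O(\eps^{-C}\mu)$. Thus $w^n$ is $O(\eps^{-C}\mu)$-close to the
unstable axis, and $f_y^{2\ell}(w^n)$ is $O(\eps^{-C}\mu)$-close to the stable axis. By
Lemma~\ref{lem:hom}(3), $w^n=w_{-\ell}+O(\eps^{-C}\mu)$. Since $f_y^{-1}$ contracts the
unstable axis, we obtain
\begin{align*}
w^i&=o+O(\eps^{-C}\mu^5)&&\text{for }n_1\leq i\leq n-n_1,\\
w^{n+\ell-i}&=w_{-i}+O(\eps^{-C}\mu)&&\text{for }0\leq i\leq n_1+\ell.
\end{align*}
Now sum the relations $\th^{i+1}=\th^i+\Theta(y,w^i)+O(\eps^{-C}\mu^5)$. As
$n\leq\mu^{-3}$,
$$
\th^{n+\ell}=\th^{n_1}+(n-2n_1)\rho(y)+\sum_{i=1}^{n_1+\ell}\Theta(y,w_{-i})
+O(\eps^{-C}\mu).
$$
For all $n$, the points at time $n_1$ lie on one and the same unstable arc, and stay over
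$\jB$ for $2n_1$ more steps. So $\th^{n_1}$ is independent of $n$ and of the orbit, up to
$O(\eps^{-C}\varkappa^{n_1})$. Hence
$$
\th^{n+\ell}=\th_\Ga+n\rho(y)+O(\eps^{-C}\mu),
$$
with $\th_\Ga$ independent of $n$. As $y$ is safe, we can choose $n$ so that
$\th_\Ga+n\rho(y)$ is $\eta$-close to $\bar\th$ (Appendix~\ref{app}, \S3).
Lemma~\ref{lem:return}(2) gives the change of $y$ at step $n+\ell$. All the other steps
together contribute at most $\mu^5$.
\end{proof}

\section{Proofs of Theorem~\ref{thm:2} and Theorem~\ref{thm:1}}\label{sec:proofs}

It remains to follow the path by jumps which always land at safe points. We first show how
to pass one resonance, and then that the path can be moved so as to meet only one resonance
at a time.

\subsection{Jumping over a hyperplane}

\begin{lemma}\label{lem:plan}
Let $b>0$ be small enough. Let $\jJ$ be a compact connected subset of the unit ball of
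$\R^d$ such that $\max_{j\in\jJ}j\cdot x\geq b$ for every unit vector $x$. Given an affine
hyperplane $\Pi$ and a unit vector $x$, there are $j_1,\dots,j_k\in\jJ$, with
$k\leq b^{-4}$, such that
$$
(j_1+\dots+j_k)\cdot x\geq b,\qquad
\dist(j_1+\dots+j_i,\Pi)\geq b/4\quad(1\leq i\leq k).
$$
\end{lemma}

\begin{proof}
If $\dist(0,\Pi)\geq2$, one jump is enough. Otherwise let $t$ be the signed distance to
$\Pi$, oriented so that it does not decrease in the direction $x$. By connectedness, a jump
can change $t$ by any amount in $[-b,b]$.

Set $R_0=4/b+2$. We first increase $t$ by steps equal to $b$, until $t\geq R_0+1$. If a step
would land in $]-b/4,b/4[$, we replace it by $b/2$, and the next step then clears this
interval. This takes $O(b^{-2})$ jumps.

We next follow a target which starts at our position and moves by $bx/2$ at each step. If
$X$ is our position relative to the target, we choose $j$ with $j\cdot X\leq-b|X|$. The new
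relative position satisfies $|X'|^2\leq|X|^2-b|X|+4$ and $|X'|\leq|X|+2$. So $|X|\leq R_0$
at all times, and $t\geq1$. After $O(b^{-3})$ steps the total displacement in the direction
$x$ exceeds $b$.
\end{proof}

By Lemmas~\ref{lem:return} and~\ref{lem:span}, there is $C_1$ such that, with
$$
\bar\mu=\eps^{-C_1}\mu,\qquad b=\eps^{2C_1},
$$
the set $\jJ(y)=-\bar\mu^{-1}\nabla\jL(y,\T^d)$ satisfies the assumptions of
Lemma~\ref{lem:plan} for all $y\in\jY$. We now fix $\eta$ so that the error in
Lemma~\ref{lem:jump} is at most $b^5\bar\mu/16$.

\subsection{Avoiding double resonances}

\begin{lemma}\label{lem:single}
There are positive powers $\eta_1,\eta_2$ of $\eps$, with $\eta_2\leq\eps^{\ka+1}/4$, and a
translate $\mathcal C$ of the curve $y_\eps$ by a vector of norm at most $\eps^{\ka+1}/4$,
with the following property. If $\dist(y,\mathcal C)\leq\eta_2$, the vectors
$(m,l)\in\Z^d\times\Z$ such that
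\begin{equation}\label{eq:near}
0<|m|\leq\eta^{-2},\qquad|m\cdot\rho(y)-2\pi l|\leq\eta_1
\end{equation}
are all proportional.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:twist} and the bounds on the derivatives of $\rho$, there is a radius
$\eta_0=\eps^C\leq\eps^{\ka+1}/4$ such that, on each ball of this radius centered on the
curve, $\rho$ is injective with image of diameter at most $1$. Also $|\det D\rho|\geq1$. So
if $m,m'$ are independent, the set of points of such a ball where $m\cdot\rho$ and
$m'\cdot\rho$ are both $2\eta_1$-close to $2\pi\Z$ has measure $O(\eta_1^2)$.

Take $\eta_2=\eps^C\eta_1$, so that each $m\cdot\rho$ with $|m|\leq\eta^{-2}$ varies by less
than $\eta_1$ over a distance $2\eta_2$. Choose $O(1/\eta_2)$ points which are
$\eta_2$-dense in the curve. The translations of norm at most $\eta_0$ which send one of
them into one of the previous sets have measure
$O(\eta^{-4d}\eta_1^2/\eta_2)=O(\eps^{-C}\eta_1)$. If $\eta_1$ is a high enough power of
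$\eps$, some translation is not of this kind.

For that translation, any two solutions $(m,l)$, $(m',l')$ of (\ref{eq:near}) have $m=im_0$
and $m'=i'm_0$, with $m_0$ primitive and $i,i'$ integers. Then
$2\pi|il'-i'l|\leq2\eta^{-2}\eta_1<1$, so $il'=i'l$.
\end{proof}

All the exponents are now fixed. We choose $\gamma_0$ large with respect to them, then $K$,
then $\eps$ small.

\subsection{From jumps to diffusion: proof of Theorem~\ref{thm:2}}

\paraga Let $\dist(y,\mathcal C)\leq\eta_2$. We first describe the safe points of the ball
$U$ with center $y$ and radius $2b^{-4}\bar\mu$. A vector $(m,l)$ with $0<|m|\leq\eta^{-2}$
which does not satisfy (\ref{eq:near}) at $y$ satisfies
$|m\cdot\rho-2\pi l|\geq\eta_1/2$ on $U$. By Lemma~\ref{lem:single}, the others, if there
are any, are integer multiples of a single $(m_0,l_0)$. By Lemma~\ref{lem:twist}, the
function $m_0\cdot\rho-2\pi l_0$ has gradient of norm at least $1$. It differs on $U$ from
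its linearization at $y$ by $O(\eps^{-C}\mu^2)$. Let $\Pi$ be the zero set of this
linearization, or a distant hyperplane if there is no resonance. Since
$b\bar\mu=\eps^{C_1}\mu$, we conclude that \emph{every point of $U$ at distance at least
$b\bar\mu/8$ from $\Pi$ is safe}.

\paraga Assume in addition that $y=y(\Ga)$ is safe, for a thin unstable arc $\Ga$. Let $x$
be a unit vector. Apply Lemma~\ref{lem:plan} to $\jJ(y)$ and $\Pi$, with origin at $y$ and
unit of length $\bar\mu$. We get angles $\bar\th_1,\dots,\bar\th_k$, and we apply
Lemma~\ref{lem:jump} successively with these angles.

On $U$, $\nabla\jL(\cdot,\bar\th_i)$ differs from $\nabla\jL(y,\bar\th_i)$ by
$O(\eps^{-C}\mu^2)$. So each jump differs from the planned one by at most $b^5\bar\mu/8$,
and the accumulated error is at most $b\bar\mu/8$. By induction, each landing point lies in
$U$ and is safe, which allows the next jump. We end with a thin unstable arc $\Ga'$,
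contained in a forward iterate of $\Ga$, such that $y(\Ga')$ is safe and
\begin{equation}\label{eq:progress}
(y(\Ga')-y)\cdot x\geq\tfrac78b\bar\mu,\qquad|y(\Ga')-y|\leq2b^{-4}\bar\mu.
\end{equation}

\paraga Mark finitely many points along $\mathcal C$, including its ends, with consecutive
distances at most $\eta_2/10$. By paragraph 1 there is a safe point $\bar\mu$-close to the
first one. Above it we take the thin unstable arc on which $y$ and $\th$ are constant and
$s=0$.

As long as the distance to the next marked point exceeds $\eta_2/10$, we apply paragraph 2
with $x$ directed towards this point. By (\ref{eq:progress}), and since
$(b^{-4}\bar\mu)^2/\eta_2$ is much smaller than $b\bar\mu$, the distance decreases by at
least $b\bar\mu/2$. For fixed $\eps$ this quantity is bounded below on $\jY$. So we come
$\eta_2/10$-close to each marked point in turn after finitely many steps, and we never leave
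the $\eta_2$-neighborhood of $\mathcal C$.

Each arc is contained in a forward iterate of the previous one. The backward orbit of a
point of the last arc therefore meets all of them. Along the corresponding trajectory, $y$
follows the path $y(\sig)$ up to $O(\eps^2)$, and $z=z^0(y)+O(\eps^2)$. Apply
$\Psi_\eps=\Id+O(\eps)$ and undo the scaling. We get a solution of $H_{\widetilde W}$, of
energy $\eps^2$, whose actions follow $\eps^2I(\sig)$ up to $O(\eps^3)$. For small $\eps$ it
is a diffusion orbit. By (\ref{eq:small}), $\widetilde W$ is as close to $W$ as we wish in
the $C^\ka$ norm. \qed

\subsection{Proof of Theorem~\ref{thm:1}}

Fix $\delta$ and a finite sequence in $\jS$. A diffusion orbit is defined by strict
inequalities on a compact time interval, so the set of $W\in\jW$ which admit one is open.
It is dense by Theorem~\ref{thm:2}. Intersect these sets over all rational $\delta>0$ and
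all finite sequences of rational points of $\jS$. This gives a residual set. As the rational
points are dense in $\jS$, its elements admit diffusion orbits for all data. \qed

\appendix

\section{Three classical tools}\label{app}
\setcounter{paraga}{0}

\paraga {\bf The Melnikov formula} (see \cite{HM}). Let $G_\eps$ be a smooth family of
Hamiltonians with two degrees of freedom. Assume that $G_0$ has a hyperbolic periodic orbit,
two branches of whose invariant manifolds coincide. Assume that $G_0$ has a first integral
$G_p$, independent of $G_0$ along this branch, whose differential vanishes on the periodic
orbit. Then, in a fixed energy level, the separation of the perturbed branches, measured by
$G_p$, is $\eps$ times a smooth function. At $\eps=0$ this function is the integral, along
the unperturbed homoclinic trajectory, of the derivative of $G_p$ along the vector field of
$\d_\eps G_\eps|_{\eps=0}$. Its simple zeros continue smoothly to homoclinic orbits, which
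are transverse for $\eps\neq0$. Everything depends smoothly on additional parameters.

\paraga {\bf Stationary phase} \cite[Theorem 7.7.5]{H}. Let $R$ be a smooth real function of
$d+1$ variables. Assume that on the support of ${\sf a}\in C_c^\infty$ it has a single
critical point $x_*$, with $\Sigma=-R''(x_*)>0$. Then, as $M\to+\infty$,
\begin{multline*}
\int e^{iMR}{\sf a}=e^{iMR(x_*)-i\pi(d+1)/4}\Big(\frac{2\pi}M\Big)^{\frac{d+1}2}
(\det\Sigma)^{-1/2}\\
\times\Big({\sf a}(x_*)+M^{-1}L_1{\sf a}+O\big(M^{-2}\norm{\sf a}_{C^{d+6}}\big)\Big),
\end{multline*}
uniformly for $R$ in a compact family. Here $L_1{\sf a}=O(\norm{\sf a}_{C^2})$. If
${\sf a}$ and its gradient vanish at $x_*$, then
$L_1{\sf a}=-\frac i2{\rm tr}(\Sigma^{-1}{\sf a}''(x_*))$.

\paraga {\bf Equidistribution.} Assume that $\dist(m\cdot\rho,2\pi\Z)\geq\mu^2$ for
$0<|m|\leq\eta^{-2}$, and that $\eta$ and $\mu\eta^{-2d}$ are small enough. Then any
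$\mu^{-3}/2$ or more consecutive multiples of $\rho$ are $\eta$-dense in $\T^d$.

Indeed, rescale a fixed bump to get a function $\phi\geq0$ of mean $1$, supported in a given
ball of radius $\eta$. Its Fourier coefficients are $O((1+\eta|m|)^{-j})$ for every $j$, so
those with $|m|>\eta^{-2}$ have sum $o(1)$. For $0<|m|\leq\eta^{-2}$, the average of
$e^{inm\cdot\rho}$ over the given values of $n$ is $O(\mu)$. The average of $\phi(n\rho)$ is
therefore $1+o(1)+O(\mu\eta^{-2d})$, which is positive.

\end{document}
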